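\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Weighted restriction on Lipschitz surfaces]{Weighted restriction estimates for Lipschitz surfaces and Ahlfors regular measures}
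\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp exponent in the $L^2$ estimate for elliptic extension operators on Lipschitz surfaces in $\R^3$. It equals $5/8$, strictly between the exponent $1/2$ for planes and the Du--Zhang exponent $2/3$ for general two dimensional measures. For Lipschitz hypersurfaces in $\R^d$ we lower the exponent from $(d-1)/d$ to $2/3$, and we show that no smaller number works in all dimensions. The upper bounds hold for variable coefficients and extend to Ahlfors regular measures. We apply them to spherical averages, eigenfunctions and the Helmholtz single layer operator. The proofs use entropy and the additive structure of sets of scales.
\end{abstract}
\maketitle

\section{Introduction}

Let $d=n+1\ge3$, and write $x=(y,t)\in\R^n\times\R$. Let $\chi\in C_c^\infty(\R^d\times\R^n)$, and let $\phi(x,\xi)$ be smooth and real near $\supp\chi$. We assume that $\phi$ is \emph{elliptic}: at each point $\partial_x\partial_\xi\phi$ has rank $n$, and if $v\ne0$ satisfies $(v\cdot\partial_x)\partial_\xi\phi=0$, then the matrix $(v\cdot\partial_x)\partial_\xi^2\phi$ is definite. Define
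\begin{equation}
T_\la f(x):=\int e^{i\la\phi(x,\xi)}\chi(x,\xi)f(\xi)\,d\xi,\qquad\la\ge1.
\end{equation}
The phases $y\cdot\xi+t|\xi|^2$ and $y\cdot\xi+t\sqrt{1-|\xi|^2}$ give the extension operators of the paraboloid and the sphere. For a class of $\alpha$-dimensional measures $\mu$, the weighted restriction problem asks for the least $\gamma$ such that
\begin{equation}\label{main}
\int|T_\la f|^2\,d\mu\le C_\e\la^{-\alpha+\gamma+\e}\|f\|_2^2\qquad\text{for all }\e>0.
\end{equation}

Most of the work on \eqref{main} concerns extension operators and Frostman measures, for which one only assumes $\mu(B(x,r))\lesssim r^\alpha$. In connection with Falconer's distance problem, Mattila \cite{Ma} obtained $\gamma=\max(0,\alpha-\frac{d-1}2)$. Wolff \cite{Wo} solved the planar problem, and Erdo\u gan \cite{Er} applied bilinear estimates in higher dimensions. Du and Zhang \cite{DZ}, building on the refined Strichartz estimates of Du, Guth and Li \cite{DGL}, proved \eqref{main} with $\gamma=\alpha/d$. Du \cite{Du} showed that this is optimal for the paraboloid when $\alpha\ge d-1$. For $d=3$ and $\alpha<2$ see the recent preprint \cite{P1}.

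When $\mu$ is the surface measure of a hypersurface, \eqref{main} is a trace inequality. For a hyperplane parallel to a direction of propagation the exponent is $1/2$. This corresponds to the bound $\la^{1/4}$ of Burq, G\'erard and Tzvetkov \cite{BGT} for eigenfunctions restricted to smooth hypersurfaces. For Lipschitz hypersurfaces, to our knowledge, the literature only places the exponent between $1/2$ and $(d-1)/d$. We determine it for $d=3$, and up to an exponentially small error for $d\ge4$. Our upper bounds use only the following property of surface measure.

\begin{definition}
Let $0<\alpha\le d$. A measure $\mu$ on $\R^d$ is (Ahlfors) $\alpha$-regular if $\mu(B(x,r))\sim r^\alpha$ for all $x\in\supp\mu$ and $0<r\le1$.
\end{definition}

\begin{theorem}\label{thm-all}
If $\mu$ is $\alpha$-regular, then \eqref{main} holds with $\gamma=\frac2{d-\alpha+2}$.
\end{theorem}

This exponent depends only on the codimension. It is smaller than $\alpha/d$ whenever $2<\alpha<d$, and it equals $2/3$ for hypersurfaces. In three dimensions one can do better.

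\begin{theorem}\label{thm-three}
If $d=3$ and $\mu$ is $2$-regular, then \eqref{main} holds with $\gamma=\frac58$.
\end{theorem}

In both theorems $C_\e$ is uniform over bounded families of amplitudes and uniformly elliptic phases, and it depends on $\mu$ only through $\alpha$ and the regularity constants. In the opposite direction we have the following.

\begin{theorem}\label{thm-example}
Let $\phi=2\pi(y\cdot\xi+t|\xi|^2)$, and let $\chi=1$ for $|x|,|\xi|\le1$. There is a Lipschitz graph in $\R^d$ whose surface measure violates \eqref{main}, with $\alpha=d-1$, for every $\gamma<\frac23-\frac16\,4^{2-d}$.
\end{theorem}

Thus the optimal exponent $\gamma_d$ for Lipschitz hypersurfaces, either for the paraboloid or for the class of all elliptic phases, satisfies
\begin{equation}
\gamma_3=\tfrac58,\qquad \tfrac23-\tfrac16\,4^{2-d}\le\gamma_d\le\tfrac23,\qquad\sup_d\gamma_d=\tfrac23 .
\end{equation}

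\begin{corollary}\label{cor}
Let $\mu$ be a compactly supported $\alpha$-regular measure. Let $\gamma=\frac58$ if $(d,\alpha)=(3,2)$, and $\gamma=\frac2{d-\alpha+2}$ otherwise. Let $\la\ge1$.
\begin{enumerate}
\item In $\R^d$ we have $\int_{S^{d-1}}|\widehat\mu(\la\om)|^2d\om\lesssim_\e\la^{-\alpha+\gamma+\e}$.
\item On a closed smooth Riemannian $d$-manifold, every solution of $-\Delta u=\la^2u$ obeys $\|u\|_{L^2(\mu)}\lesssim_\e\la^{(d-1-\alpha+\gamma)/2+\e}\|u\|_2$. On Lipschitz hypersurfaces the bound is $\la^{1/3+\e}$, and $\la^{5/16+\e}$ if $d=3$.
\item Let $\Gamma$ be the boundary of a bounded Lipschitz domain in $\R^d$, and let $G_\la$ be the outgoing fundamental solution of $-\Delta-\la^2$. The single layer operator $\mathcal S_\la g=G_\la*(g\,d\sigma_\Gamma)$ has norm $O(\la^{-1/3+\e})$ on $L^2(\Gamma)$, and $O(\la^{-3/8+\e})$ if $d=3$.
\end{enumerate}
\end{corollary}

Restriction of eigenfunctions to rough sets was studied in \cite{EP}. For $\mathcal S_\la$, the bound $\la^{(d-3)/2}$ on Lipschitz boundaries is in \cite{CGLL,CS}, and the bound $\la^{-1/2}\log\la$ on piecewise smooth ones is in \cite{GS,HT}. Our proof of (3), with \cite{DZ} as its input, would give $\la^{-1/d+\e}$.

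\begin{remark}\rm
We do not determine $\gamma_d$ exactly for a fixed $d\ge4$; the gap is at most $1/96$. Our examples use the arithmetic of the paraboloid, and we do not claim that Corollary \ref{cor} is sharp.
\end{remark}

Here is the idea of the proof. We split the frequency domain repeatedly by a large factor $K$, and follow a random point together with a random chain of caps. Each spatial scale $K^w$ should save the factor $K^{d-\alpha}$ coming from the density of $\supp\mu$, but interference can destroy this saving. Suppose that the caps of size $K^{-j}$ branch in a direction $e$, and that the time coordinate along a ray is not determined at scale $K^{w+j}$. Moving forward along one ray and backward along another shows that the point is equidistributed in direction $e$ at scale $K^w$. Interference in that direction then gives no net gain. Consequently, sums of bad scales that share a direction are scales at which time is frozen, and each frozen scale saves a factor $K$. This reduces the problem to lower bounds for sumsets.

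The multiscale use of entropy follows Hochman and Shmerkin \cite{HS}, and the notion of saturation along a subspace follows Hochman \cite{Ho}. The forward and backward motion is a version of the commutator argument of Einsiedler and Katok \cite{EK}. Sorting caps by the subspace they span goes back to Bourgain and Guth \cite{BG}. Gains from Ahlfors regularity were found by Orponen \cite{Or} for projections, and by Demeter and Fu \cite{DF} for decoupling with regular frequency sets. Entropies of time and direction variables also appear in \cite{P2}.

Section 2 contains the proof of Theorem \ref{thm-all}, and Section 3 that of Theorem \ref{thm-three}. Section 4 gives the examples and the applications. Three lemmas used in Section 2 are proved in the appendices, Sections 5 and 6.

\medskip
{\bf Notations:}
\begin{itemize}
\item Implicit constants may depend on $d,\phi,\chi$ and the regularity constants. They do not depend on $\la$, or on the parameters $m,K,N$ below, unless a subscript says so.
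\item $[z]_w=\lfloor K^{-w}z\rfloor$, taken in each coordinate.
\item $\pi_V$ is the orthogonal projection onto $V$, and $a_+=\max(a,0)$.
\item The scales $w,\tau,j$ are integers, and intervals of scales are sets of integers.
\end{itemize}

\section{A dimension-free estimate}

The goal of this section is Theorem \ref{thm-all}. Its combinatorial input is the arithmetic removal lemma \cite[Theorem 1.5]{Gr}.

\begin{theorem}[Green]\label{removal}
For each $\eta>0$ there is $\eta'>0$ with the following property. Let $A_1,A_2,A_3$ be subsets of a finite abelian group $H$ such that $a_1+a_2=a_3$ has at most $\eta'|H|^2$ solutions with $a_i\in A_i$. Then all solutions can be destroyed by deleting at most $\eta|H|$ elements from each $A_i$.
\end{theorem}

Put $c=d-\alpha$. Given $\e$, we choose large integers $m,K,N$ in this order, set $\delta=K^{-N}$, and then take $\la$ large. Let $J$ be the least integer with $K^{2J}\ge\la$. After a partition of unity and affine changes of variables, we may assume that $\chi$ and $f$ are supported in $|x|,|\xi|\le\delta$, that $\|f\|_2=1$, and that at the origin
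\begin{equation}\label{normal}
\partial_y\partial_\xi\phi=\mathrm{Id},\qquad\partial_t\partial_\xi\phi=0,\qquad\partial_t\partial_\xi^2\phi=-\mathrm{Id}.
\end{equation}
The changes of variables, the size of the domain of $\phi$ and the bounds on its derivatives are controlled independently of $\delta$.

Let $\phi^\la(x,\xi)=\la\phi(x/\la,\xi)$, and let $X$ be a maximal $1$-separated subset of $(\la\supp\mu)\cap B(0,\delta\la)$. We may assume $X\ne\emptyset$. By regularity, for every $w\ge0$,
\begin{equation}\label{cover}
X\cap B(x,K^{w+1})\text{ is covered by }O(K^\alpha)\text{ balls of radius }K^w.
\end{equation}

\medskip\noindent{\bf A random chain of caps.}
For $0\le j\le J$, cut $[-\frac12,\frac12)^n$ into cubes $\theta$ of side $K^{-j}$. Those with $f_\theta:=f1_\theta\ne0$ are the \emph{caps of level $j$}, and $\theta_0$ is the cap of level $0$. For each cap fix $\xi_\theta\in\theta$ with $|\xi_\theta|\le\delta$, and set $Z_\theta(x)=\partial_\xi\phi^\la(x,\xi_\theta)$. The level curves of $Z_\theta$ are the rays associated to $\theta$. For $|x|\lesssim\delta\la$ we have
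\begin{equation}\label{Z}
\nabla Z_\theta=(\mathrm{Id},0)+O(\delta),\qquad|\nabla(Z_\theta-Z_{\theta'})|\lesssim|\xi_\theta-\xi_{\theta'}|.
\end{equation}
In particular $(Z_\theta,t)$ are bi-Lipschitz coordinates. For $\theta$ of level $j$, define the local energy
\[
M_\theta(x)=\|e^{i\phi^\la(x,\cdot)}f_\theta\|_{(j)}^2>0,\qquad\|g\|_{(j)}^2=\int_{\R^n}|\widehat g(K^jz)|^2(1+|z|^2)^{-d}dz .
\]

\begin{lemma}\label{constant}
Let $\theta$ have level $j$. If $|Z_\theta(x)-Z_\theta(x')|\lesssim K^j$ and $|t-t'|\lesssim K^{2j}$, then $M_\theta(x)\sim M_\theta(x')$. If $j=J$, then
\[
\sum_{k\in\Z^n}\sup\{M_\theta(x):x\in X,\ [Z_\theta(x)]_J=k\}\lesssim K^{-nJ}\|f_\theta\|_2^2 .
\]
\end{lemma}

We prove this in Section 5. Let $A=\sum_{x\in X}M_{\theta_0}(x)$. Duality of $H^{d}$ and $H^{-d}$ gives $|T_\la f(x/\la)|^2\lesssim_\delta M_{\theta_0}(x)$. So the left side of \eqref{main} is $\lesssim_\delta\la^{-\alpha}A$, and we have to prove
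\begin{equation}\label{goal}
\log_KA\le2J(\gamma+\e).
\end{equation}

Choose $x\in X$ with probability $M_{\theta_0}(x)/A$. Given $x$ and $\theta_w$, choose a child $\theta_{w+1}$ of $\theta_w$ with probability proportional to $M_{\theta_{w+1}}(x)$. The gain from interference at scale $w$ is
\[
g_w=\log_K\Big(M_{\theta_w}(x)\Big/\sum_{\theta'\text{ child of }\theta_w}M_{\theta'}(x)\Big),\qquad0\le w<J.
\]
Multiplying the transition probabilities gives
\begin{equation}\label{prob}
\PP(x,\theta_J)=A^{-1}M_{\theta_J}(x)K^{g_0+\dots+g_{J-1}}.
\end{equation}

Fix a finite $\frac1{100}$-net $\Omega\subset S^{n-1}$. For $0\le j\le J-2$, we say that $\om\in\Omega$ is \emph{present at $j$} if $\theta_j$ contains caps $\theta',\theta''$ of level $j+2$ such that
\begin{itemize}
\item each has conditional probability at least $K^{-5n}$ given $(x,\theta_j)$;
\item $|\xi_{\theta'}-\xi_{\theta''}|\ge K^{-j-1}$;
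\item the unit vector $e$ in the direction of $\xi_{\theta'}-\xi_{\theta''}$ satisfies $|e-\om|\le\frac1{50}$.
\end{itemize}
We select one such pair as a function of $(x,\theta_j,\om)$, and call its unit vector $e_{j,\om}$. The \emph{label at $j$} is the list of present directions together with their selected pairs. It is empty for $j>J-2$. Given $\theta_j$, it takes at most $K^{O(1)}$ values.

Independently of $(x,\theta_J)$, let $\cJ$ be the set of values of $m$ independent uniform samples from $[1,J]$. Write $Z^j=Z_{\theta_j}(x)$. Let $\cP^\circ(w,\tau,j)$ be the partition of the sample space generated by
\[
\theta_j,\qquad[Z^j]_w,\qquad[t]_\tau .
\]
Its atoms correspond to tubes of width $K^w$ and length $K^\tau$. Let $\cP(w,\tau,j)$ be its refinement by the labels at all $i\in\cJ$ with $i\le j$.

\medskip\noindent{\bf Information.}
For partitions $\cA,\cB$, let $I(\cA|\cB)$ be the random variable $-\log_K\PP(A'|B')$, where $A',B'$ are the atoms containing the sample point. It is computed with $\cJ$ fixed, whereas $\E$ includes the average over $\cJ$. We write
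\begin{align*}
F\lessapprox G\quad&\text{if}\quad\E(F-G)_+\lesssim_m1/\log K,\\
F\preceq G\quad&\text{if}\quad\E(F-G)_+\lesssim_mJ/\log K.
\end{align*}
A relation holds \emph{on an event} if it holds after multiplication by the indicator of that event. We may concatenate $O_m(1)$ relations, and a sum of $O(J)$ relations $\lessapprox$ is a relation $\preceq$.

Suppose $F\ge0$ and $\sum_{A'\in\cA}\sup_{A'\cap B'}F\lesssim1$ for each $B'\in\cB$. Then $\E[FK^{I(\cA|\cB)}]\lesssim1$, and hence
\begin{equation}\label{gibbs}
I(\cA|\cB)+\log_KF\lessapprox0.
\end{equation}
Two special cases will be used without comment. First, $I(\cA|\cB)\lessapprox a$ if each atom of $\cB$ meets $O(K^a)$ atoms of $\cA$. Second, $I(\cA|\cB\vee\cC)\lessapprox I(\cA|\cB)$. By the first fact and the chain rule, we may interchange two partitions, up to $\approx$, if each atom of either meets $O(1)$ atoms of the other.

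For a subspace $V\subset\R^n$ determined by $\theta_j$ and the labels in $\cP(\cdot,\cdot,j)$, put
\begin{align*}
s(w,\tau,j)&=I\big([t]_\tau\,\big|\,\cP(w,\tau+1,j)\big),\\
z_V(w,\tau,j)&=I\big([\pi_{V^\perp}Z^j]_w\,\big|\,\cP(w+1,\tau,j)\big),\qquad z=z_{\{0\}}.
\end{align*}
Then $s\lessapprox1$, and the chain rule gives
\begin{gather}
(z-z_V)(w,\tau,j)\approx I\big([Z^j]_w\,\big|\,\cP(w+1,\tau,j)\vee[\pi_{V^\perp}Z^j]_w\big),\label{split}\\
z(w,\tau+1,j)-z(w,\tau,j)=s(w+1,\tau,j)-s(w,\tau,j).\label{square}
\end{gather}
Let $1\le j\le j'$ and $\tau\le w+j$. By \eqref{Z}, $Z^{j'}-Z^j$ varies by $O(K^w)$ on each atom of $\cP(w+1,\tau,j)\vee\theta_{j'}$ and of $\cP(w+1,\tau,j')$. So, up to $\approx$, replacing $j$ by $j'$ only adds conditioning, and
\begin{equation}\label{frame}
z_V(w,\tau,j')\lessapprox z_V(w,\tau,j),\qquad s(w,\tau-1,j')\lessapprox s(w,\tau-1,j).
\end{equation}

For $0\le\tau<2J$ and $0\le w<J$, set
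\[
s_\tau=s(\lfloor\tau/2\rfloor+1,\tau,J),\qquad Q_w=n-z(w,2w,J)-g_w,
\]
and define the total saving $L=\sum_wQ_w+\sum_\tau(1-s_\tau)$. Along the nested partitions $\cP(w,2w,J)$ the chain rule reads
\[
I(\cP(0,0,J))=I(\cP(J,2J,J))+\sum_wz(w,2w,J)+\sum_\tau s_\tau .
\]
Each atom of $\cP(0,0,J)$ contains $O(1)$ sample points. By Lemma \ref{constant} and \eqref{gibbs},
\[
I(\cP(J,2J,J))+\log_KM_{\theta_J}(x)\lessapprox-nJ+O(m),
\]
where $O(m)$ accounts for the labels. Taking logarithms in \eqref{prob}, we obtain
\begin{equation}\label{AL}
\log_KA\preceq2J-L.
\end{equation}

\medskip\noindent{\bf Two lemmas at a single scale.}
The first says that interference can only exploit concentration in the directions that are present. Its proof is in Section 5.

\begin{lemma}\label{interference}
For all $w<J$ we have $Q_w\gtrapprox0$. Let $w\le J-2$, and let $V$ be determined by $\theta_J$ and the labels at $\cJ$. On the event that every $\om$ present at $w$ has $\dist(\om,V)\le\frac12$, we have
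\[
Q_w\gtrapprox n-\dim V-z_V(w,2w,J).
\]
\end{lemma}

Let $\cR$ be a partition. At a sample point with time $t$, we call $\tau$ \emph{active for $\cR$} if a random point of the same atom has, with probability at least $\frac12$, a time $t'$ with $|[t']_\tau-[t]_\tau|\ge2$. In each atom at most five values of $[t]_\tau$ fail this condition. So by \eqref{gibbs},
\begin{equation}\label{inactive}
I([t]_\tau|\cR)\lessapprox0\quad\text{on the event that $\tau$ is not active for $\cR$.}
\end{equation}
Let $S$ be the random set of $\tau\in[0,2J)$ that are active for $\cP^\circ(\lfloor\tau/2\rfloor+1,\tau+1,J)$, and let $D=[0,2J)\setminus S$. These sets do not depend on $\cJ$, and
\begin{equation}\label{dead}
1-s_\tau\gtrapprox1_D(\tau).
\end{equation}

If $\om$ is present at $j\in\cJ$, we measure the failure of equidistribution along $e=e_{j,\om}$ by
\[
\Delta_{j,\om}(w)=\big(1-(z-z_{\R e})(w,w+j,j)\big)_+ .
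\]

\begin{lemma}[Saturation]\label{saturation}
Fix $k\in\{2,3,4\}$ and $\om\in\Omega$. For each $\cJ$, consider any collection of pairs $(j,w)$ with $j\in\cJ$ and $j\le w\le2J-j$. For each pair put $\tau=w+j-k$, and let $\cR$ be $\cP(w',\tau+1,j')$ or $\cP^\circ(w',\tau+1,j')$ for some $w'\le w$ and $j'\ge j$. Let $\Xi_{j,w}$ be the event that $\om$ is present at $j$ and $\tau$ is active for $\cR$. Then
\[
\sum_{(j,w)}\Delta_{j,\om}(w)1_{\Xi_{j,w}}\preceq0 .
\]
\end{lemma}

This is proved in Section 6.

\medskip\noindent{\bf From balls to tubes.}
Regularity concerns balls, while $L$ concerns tubes. To compare them, let $j(w,\tau)$ be the least $j\in\cJ\cup\{J\}$ with $j\ge\tau+1-w$. For $0\le w<2J$ define
\begin{align*}
R_w={}&1-s(w+1,w,j(w,w))\\
&+\sum_{w\le\tau<\min(2w,2J)}\big[z(w,\tau+1,j(w,\tau))-z(w,\tau,j(w,\tau))\big].
\end{align*}
We regard these terms as row $w$ of an array with columns $\tau$, the initial term lying in column $w$. Along a row or a column, $j(w,\tau)$ changes at most $m$ times. A stretch of a row with constant $j$ telescopes to a quantity $\gtrapprox0$, so $R_w\gtrapprox0$.

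\begin{lemma}\label{row}
Let $0\le r\le n$, let $j_1\le\dots\le j_r\le\min(w,2J-w)$ belong to $\cJ$, and let $\om_1,\dots,\om_r\in\Omega$. Consider the event that each $\om_i$ is present at $j_i$, and that each $e_i=e_{j_i,\om_i}$ has distance at least $\frac1{20}$ from the span of the earlier ones. Let $V=\operatorname{span}(e_1,\dots,e_r)$. On this event,
\[
R_w+\sum_i\Delta_{j_i,\om_i}(w)\gtrapprox
\begin{cases}c+r-n+z_V(w,2w,J)&\text{if }w<J,\\ c&\text{if }r=n.\end{cases}
\]
\end{lemma}

\begin{proof}
We move along the row with a state $(\tau,j,W)$, starting from $(w,j_0,\{0\})$, where $j_0=j(w,w)$. Let $\Sigma$ be the sum of the brackets passed and the terms $\Delta$ used so far. We claim that
\begin{equation}\label{invariant}
\Sigma+z(w,w,j_0)\gtrapprox\dim W+z_W(w,\tau,j).
\end{equation}
Initially this is an equality. There are three kinds of moves.

We may increase $\tau$ with $j$ fixed. This adds the increment of $z$ to $\Sigma$. By \eqref{split} the increment of $z-z_W$ is $\gtrapprox0$, so \eqref{invariant} persists.

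We may increase $j$ when $\tau\le w+j$. This preserves \eqref{invariant} by \eqref{frame}.

At $(\tau,j)=(w+j_i,j_i)$ we replace $W$ by $W'=W+\R e_i$. The projection onto $e_i^\perp$ determines the projection onto $W'^\perp$. The projections onto $e_i^\perp$ and $W^\perp$ together determine a vector, with Lipschitz constant $O(1)$. Hence, with $\cP=\cP(w+1,\tau,j)$,
\begin{align*}
z_W-z_{W'}&\approx I\big([\pi_{W^\perp}Z^j]_w\,\big|\,\cP\vee[\pi_{W'^\perp}Z^j]_w\big)\\
&\gtrapprox I\big([\pi_{W^\perp}Z^j]_w\,\big|\,\cP\vee[\pi_{e_i^\perp}Z^j]_w\big)
\approx z-z_{\R e_i}\ge1-\Delta_{j_i,\om_i}(w).
\end{align*}
So \eqref{invariant} persists again.

After $O(m)$ moves we reach the end of the row with $j=J$ and $W=V$. Finally, \eqref{cover} gives $s(w+1,w,j_0)+z(w,w,j_0)\lessapprox\alpha$. The lemma follows, since $1-\alpha=c-n$ and $z_{\R^n}=0$.
\end{proof}

\begin{lemma}\label{column}
Let $L'=\sum_{J\le\tau<2J}\big(1-s(J,\tau,j(J,\tau))\big)$. For fixed $u,v\in[0,J]$,
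\begin{gather*}
\sum_{w<u}R_w\preceq\sum_{\tau<2u}(1-s_\tau),\qquad\sum_{w\ge J}R_w\preceq L',\\
L'+\sum_{v\le w<J}R_w\preceq\sum_{\tau\ge v}(1-s_\tau).
\end{gather*}
\end{lemma}

\begin{proof}
Fix a column $\tau$ and rewrite its brackets by \eqref{square}. Their sum over an interval of rows telescopes, except where $j(w,\tau)$ changes. As $w$ decreases, $j(w,\tau)$ increases, so by \eqref{frame} each change contributes a term $\lessapprox0$. Moreover $s_\tau\lessapprox s(w,\tau,j)\lessapprox1$ for every triple that occurs. Hence any interval of rows contributes $\lessapprox1-s_\tau$.

For $\tau\ge J$, put $s'=s(J,\tau,j(J,\tau))$. In the same way, the rows $w\ge J$ contribute $\lessapprox1-s'$, and the rows $v\le w<J$ contribute $\lessapprox s'-s_\tau$. Now sum over $\tau$, noting that the rows $w<u$ lie in columns $\tau<2u$, and the rows $w\ge v$ lie in columns $\tau\ge v$.
\end{proof}

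\begin{proof}[Proof of Theorem \ref{thm-all}]
Call $\om,\om'\in\Omega$ \emph{close} if $\min|\om\pm\om'|\le\frac18$. Put $S^+=S+\{2,3,4\}$, and let
\[
W(w,\om)=\{j\in[1,w]:w+j\in S^+,\text{ and some }\om'\text{ close to }\om\text{ is present at }j\}.
\]
Let $B_\om$ be the set of $w$ at which $\om$ is present and $W(w,\om)\cap\cJ=\emptyset$. The sets of bad and good scales are $B=\bigcup_\om B_\om$ and $G=[0,J-2]\setminus B$.

Let $w\in G$. For each $\om$ present at $w$, choose $j\in W(w,\om)\cap\cJ$ and a corresponding vector $e_{j,\om'}$. Go through these vectors in order of increasing $j$, keeping a vector if its distance from the span of those already kept is at least $\frac14$. Let $V$ be the span of the vectors kept. Every $\om$ present at $w$ is within $\frac18+\frac1{50}+\frac14<\frac12$ of $V$. The list of indices $(j,\om')$ that we keep has $O_m(1)$ possible values, and for each value Lemmas \ref{interference} and \ref{row} give
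\[
Q_w+R_w+\sum\Delta_{j,\om'}(w)\gtrapprox c .
\]
For each index used here, $\tau=w+j-k\in S$ for some $k\in\{2,3,4\}$, and $\lfloor\tau/2\rfloor+1\le w$. So Lemma \ref{saturation} controls the sum of all the terms $\Delta$. For $w\notin G$ we use $Q_w+R_w\gtrapprox0$. Altogether,
\begin{equation}\label{good}
\sum_{w<J}\big(c1_G(w)-Q_w-R_w\big)_+\preceq0 .
\end{equation}
Together with Lemma \ref{column}, \eqref{dead} and $Q_w\gtrapprox0$, this shows that for fixed $u\in[0,J]$,
\begin{equation}\label{L1}
L\succeq c\,|G\cap[0,u)|+|D\cap[2u,2J)|.
\end{equation}

The sets $W(w,\om)$ do not depend on $\cJ$. Since $p(1-p)^m\le1/m$ for $0\le p\le1$,
\begin{equation}\label{pairs}
\E\sum_\om\sum_{w\in B_\om}|W(w,\om)|\lesssim J^2/m .
\end{equation}
Recall that $K$ is large in terms of $m$. By Markov's inequality we can fix an outcome $(x,\theta_J,\cJ)$ for which the sum in \eqref{pairs} is $O(J^2/m)$, and for which any $O_m(1)$ prescribed relations $\preceq$ hold with error at most $J/m$. We prescribe \eqref{AL}, and \eqref{L1} for $u=0$ and $u=J$. From now on $o(J)$ denotes a quantity bounded by $\eta(m)J$, where $\eta(m)\to0$ as $m\to\infty$.

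If $1\le j\le w$ both lie in $B_\om$ and $j+w\in S^+$, then $j\in W(w,\om)$. So only $O(J^2/m)$ pairs in $B_\om\times B_\om$ have their sum in $S^+$. Apply Theorem \ref{removal} to $B_\om,B_\om,S^+$ in $\Z/8J\Z$. We get $B_\om'\subset B_\om$ with $|B_\om\setminus B'_\om|=o(J)$ and $|(B'_\om+B'_\om)\cap S^+|=o(J)$. Therefore
\begin{equation}\label{sumset}
\big|\big(B'_\om+B'_\om-\{2,3,4\}\big)\setminus D\big|=o(J).
\end{equation}
In particular,
\begin{equation}\label{double}
2w-2,\ 2w-3\in D\quad\text{for all but }o(J)\text{ elements }w\in B.
\end{equation}
Thus $|D|\ge2|B|-o(J)$, and \eqref{L1} yields
\[
L\ge\max\big(c(J-|B|),\,2|B|\big)-o(J)\ge\frac{2cJ}{c+2}-o(J).
\]
By \eqref{AL}, this proves \eqref{goal} with $\gamma=2/(c+2)$ once $m$ is large.
\end{proof}

\section{The sharp estimate in three dimensions}

We turn to Theorem \ref{thm-three}. So far we have used only the diagonal of the sumset in \eqref{sumset}. When $n=2$ we can use all of it, through the following form of Freiman's $3k-4$ theorem (see \cite{LS}).

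\begin{theorem}[Freiman]\label{freiman}
If $H\subset\Z$ is finite and its differences have greatest common divisor $1$, then
\[
|H+H|\ge\min(3|H|-3,\ |H|+\max H-\min H).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-three}]
We keep the notation of Section 2, with $n=2$ and $c=1$, and return to the point before an outcome was fixed. By \eqref{good}, \eqref{dead} and Lemma \ref{column}, for fixed $0\le2u\le v\le J$,
\begin{equation}\label{L2}
L\succeq|G\cap[0,u)|+|D\cap[2u,v)|+|G\cap[v,J)|+L'.
\end{equation}

We first show that a second direction forces a saving at large scales. Let $\sigma$ be the least element of $\cJ$ for which there are $j\in\cJ$ with $j\le\sigma$, a direction $\om$ present at $j$, and a direction $\om'$ present at $\sigma$, such that $\om$ and $\om'$ are not close. If there is no such element, put $\sigma=J$. We claim that
\begin{equation}\label{large}
3L'\succeq J-\sigma .
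\end{equation}
Let $D'$ be the set of $\tau\in[J,2J)$ that are not active for $\cP(J,\tau+1,j(J,\tau))$. By \eqref{inactive}, $L'\succeq|D'|$. Suppose $\sigma<J$. Then $\dist(e_{\sigma,\om'},\R e_{j,\om})\ge\frac1{20}$. For all but $2|D'|$ values $w\in(J,2J-\sigma]$, neither $w+j-2$ nor $w+\sigma-2$ lies in $D'$. For these $w$ we use Lemma \ref{row} with $r=n=2$. Lemma \ref{saturation} controls the resulting terms $\Delta$, because $J\le w$ and $j(J,w+i-2)\ge i$ for $i=j,\sigma$. Hence
\[
L'\succeq\sum_{w\ge J}R_w\succeq J-\sigma-2|D'|,
\]
and \eqref{large} follows.

Call $w$ \emph{exceptional} if some direction present at $w$ is not present at any $j\in\cJ$ with $j\le w$. For a given $\om$, the first $k$ positive scales at which it is present are missed by $\cJ$ with probability $(1-k/J)^m$. So the expected number of exceptional scales is $O(J/m)$.

Now fix an outcome as in Section 2. We require in addition that there are $O(J/m)$ exceptional scales. We also prescribe \eqref{large}, and \eqref{L1}, \eqref{L2} for all admissible multiples $u,v$ of $\lfloor J/m\rfloor$. After rounding down, \eqref{L1} and \eqref{L2} hold for all admissible $u,v$ with error $o(J)$. We omit errors $o(J)$ for the rest of the proof.

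Consider the bad scales below $\sigma$ that are not exceptional. By the definition of $\sigma$, all directions present at these scales are pairwise close. So the proof of \eqref{sumset} applies to this whole set at once. After deleting $o(J)$ elements we obtain a set $B_1$ such that $B_1+B_1-\{2,3,4\}$ lies in $D$, apart from $o(J)$ elements. Write
\[
\beta_1=|B_1|,\qquad\beta_2=|B\cap[\sigma,J)|,\qquad p=\min B_1,\qquad q=\max B_1,
\]
with $p=q=0$ if $B_1$ is empty. By \eqref{large}, $L'\ge\beta_2/3$. We derive three bounds for $L$.

First, \eqref{L2} with $u=v=0$ gives
\begin{equation}\label{i}
L\ge J-\beta_1-\tfrac23\beta_2 .
\end{equation}

Second, apply Theorem \ref{freiman} to $H=B_1+\{0,1\}$. It shows that $D\cap[2p,2\sigma)$ has at least $\min(3\beta_1,\beta_1+q-p)$ elements. By \eqref{double}, $D\cap[2\sigma,2J)$ has at least $2\beta_2$ elements. All but $o(J)$ scales below $p$ are good, so \eqref{L1} with $u=p$ gives
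\begin{equation}\label{ii}
L\ge\min(3\beta_1,\ \beta_1+q)+2\beta_2 .
\end{equation}

Third, take $v=q$ and $u=\min(p,\lfloor q/2\rfloor)$. We check that $u+|D\cap[2u,q)|\ge\beta_1$. If $q\le2p$, this holds because $\beta_1\le q-p\le q/2$. If $q>2p$, the set $(B_1\cap[p,q-p])+p-2$ supplies at least $\beta_1-p$ elements of $D\cap[2p,q)$. So \eqref{L2} gives
\begin{equation}\label{iii}
L\ge\beta_1+J-q-\tfrac23\beta_2 .
\end{equation}

If the minimum in \eqref{ii} is $3\beta_1$, add three times \eqref{i} to \eqref{ii}. Otherwise add twice \eqref{i} to \eqref{ii} and \eqref{iii}. In both cases $4L\ge3J$. By \eqref{AL} we have $\log_KA\le\frac54J+o(J)$, which is \eqref{goal} with $\gamma=\frac58$.
\end{proof}

\section{Examples and applications}

The examples combine a Knapp example with several periodic solutions, as in \cite{Du}. Here the periods are chosen so that exactly one coordinate is confined at each scale.

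\begin{proof}[Proof of Theorem \ref{thm-example}]
Let $H$ be a large integer and $R=H^{2\cdot4^{d-2}}$. For $1\le i\le d-2$ let $H_i=R^{4^{-i}/2}$. These are integers, with $H_1^4=R^{1/2}$, $H_{i+1}^4=H_i$ and $H_{d-2}=H$. Let $c_0>0$ be small in terms of $d$. Let $F$ be the set of $\xi$ such that $|\xi_{d-1}|\le c_0R^{-1/2}$ and
\[
\dist\big(\xi_i,\{kH_i^{-2}:1\le k\le H_i\}\big)\le c_0R^{-1}\qquad(i\le d-2).
\]
Let $\Sigma_R$ be the set of $(y,t)\in[-R,R]^d$ such that $|y_{d-1}|\le c_0R^{1/2}$, $y_{d-2}\in H^2\Z$, and
\[
\dist(y_i,H_i^2\Z)\le c_0H_i,\qquad\dist(t,H_i^4\Z)\le c_0H_i^2\qquad(i\le d-2).
\]
On $\Sigma_R\times F$ we have $y\cdot\xi+t|\xi|^2\in\Z+O(c_0)$. So $|T_\la1_F(x/\la)|\gtrsim|F|$ for $x\in\Sigma_R$ and $\la\ge dR$. With $P=\prod_iH_i$, we have
\[
|F|\sim PR^{-(d-2)-1/2},\qquad\mathcal H^{d-1}(\Sigma_R)\sim R^{d-1/2}P^{-3}H^{-1}.
\]
It follows that
\begin{equation}\label{lower}
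\|1_F\|_2^{-2}\int_{\Sigma_R}|T_\la1_F(x/\la)|^2\,d\mathcal H^{d-1}\gtrsim RP^{-2}H^{-1}=R^{\frac23-\frac164^{2-d}}.
\end{equation}

Let $h$ be the difference of two points of $\Sigma_R$, and let $\rho=|h|_\infty$. Then some coordinate of $h$ has size at most $\rho/2$. Indeed, one may take
\begin{itemize}
\item the coordinate $y_{d-2}$ if $2\rho\le H$;
\item the coordinate $y_i$ if $H_i\le2\rho\le H_i^2$;
\item the coordinate $t$ if $H_i^2\le2\rho\le H_i^4$;
\item the coordinate $y_{d-1}$ if $2\rho\ge R^{1/2}$.
\end{itemize}

For large $k$, let $R_k$ correspond to $H=2^{k^2}$, and put $\la_k=100d\,2^kR_k$. The union of the sets $(2^{-k},0,\dots,0)+\la_k^{-1}\Sigma_{R_k}$ has the same property. So all its chords make an angle $\gtrsim1$ with the line through $(1,\dots,1)$, and it is contained in a Lipschitz graph over the orthogonal complement of that line. A translation in $x$ corresponds to multiplying $f$ by a unimodular function. Since $R_k=\la_k^{1-o(1)}$, the theorem follows from \eqref{lower}.
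\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Cover the sphere by finitely many graphs. The dual form of \eqref{main} is
\begin{equation}\label{dual}
\int_{S^{d-1}}|\widehat{g\mu}(r\om)|^2d\om\lesssim_\e(1+r)^{-\alpha+\gamma+\e}\|g\|_{L^2(\mu)}^2 .
\end{equation}
Taking $g=1$ gives (1).

For (2) we use the standard reproducing operator \cite[Lemma 5.1.3]{So}. Up to an error which is $O(\|u\|_2)$ in $L^\infty$,
\[
u(x)=\la^{(d-1)/2}\int e^{-i\la d_g(x,x')}a_\la(x,x')u(x')\,dx'.
\]
Here $a_\la$ is bounded in $C^\infty$, and is supported where the distance $d_g$ is comparable to a small constant. Localize, and foliate the domain of $x'$ by hypersurfaces transverse to the geodesics from $x$. On each leaf, $x'\mapsto\partial_xd_g(x,x')$ parametrizes a piece of the unit cosphere, so the phase is elliptic. Now apply \eqref{main} on each leaf and use Minkowski's inequality.

For (3) we argue as in \cite{GS}. Let $\mu=\sigma_\Gamma$ and $\|g\|_{L^2(\mu)}=\|h\|_{L^2(\mu)}=1$. Then
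\begin{gather*}
\langle\mathcal S_\la g,h\rangle=(2\pi)^{-d}\int_0^\infty\frac{F(r)\,dr}{r^2-(\la+i0)^2},\\
F(r)=r^{d-1}\int_{S^{d-1}}\widehat{g\mu}(r\om)\overline{\widehat{h\mu}(r\om)}\,d\om .
\end{gather*}
Apply \eqref{dual} to $g$, $h$ and their products with the coordinate functions. This gives $|F|+|F'|\lesssim(1+r)^{\gamma+\e}$. Using the bound on $F'$ where $|r-\la|\le\frac12$, we find that the integral is $O(\la^{\gamma-1+2\e})$.
\end{proof}

\section{Appendix: Local energy and interference}

This appendix supplies Lemmas \ref{constant} and \ref{interference}. We need two properties of $\|\cdot\|_{(j)}$, which is a rescaled $H^{-d}$ norm.
\begin{itemize}
\item[(a)] Suppose $|\partial^\beta\psi|\lesssim K^{j|\beta|}$ for $|\beta|\le d$ on a neighbourhood of $\supp g$ of radius $\sim K^{-j}$. Then $\|\psi g\|_{(j)}\lesssim\|g\|_{(j)}$.
\item[(b)] If $g$ is supported in a cap of level $j+1$, then $\|g\|_{(j)}\lesssim\|g\|_{(j+1)}$.
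\end{itemize}
Property (a) is dual to the Leibniz rule in $H^d$. For (b), let $W(z)=(1+|z|^2)^{-d}$ and $G(z)=|\widehat g(K^{j+1}z)|^2$. The support condition gives $G\lesssim G*W$, and it remains to note that $(K^nW(K\cdot))*W\lesssim W$.

\begin{proof}[Proof of Lemma \ref{constant}]
Near $\theta$, the function $\phi^\la(x,\cdot)-\phi^\la(x',\cdot)$ has gradient $O(K^j)$, and its higher derivatives are $O(|x-x'|)=O(K^{2j})$. So the first assertion follows from (a).

When $j=J$, the same bounds hold for $\phi^\la(x,\xi)-Z_\theta(x)\cdot\xi$, because $\la\le K^{2J}$. Thus $[Z_\theta(x)]_J=k$ implies
\[
M_\theta(x)\lesssim\int|\widehat{f_\theta}(K^Jz)|^2W(z+k)\,dz .
\]
Sum in $k$ and apply Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{interference}]
We begin with the second assertion. Fix an atom of $\cP(w+1,2w,J)\vee[\pi_{V^\perp}Z^J]_w$ that meets the event, and let $x_0$ be the position of a sample point in the intersection. The subspace $V$ and the cap $\theta=\theta_w$ are constant on the atom. By \eqref{gibbs} and \eqref{split}, it suffices to show that
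\begin{equation}\label{sumgain}
\sum_k\ \sup_{[Z^J]_w=k}K^{g_w}\lesssim K^{\dim V},
\end{equation}
where the suprema are taken within the atom.

For $b\in V$ put $x_b=x_0+(K^{w+1}b,0)$. Let $x$ be a position in the atom, and let $b\in V$ satisfy $Z^J(x)=Z^J(x_0)+K^{w+1}b+O(K^w)$. Such $b$ fill a ball of radius $\sim K^{-1}$ in $V$, and $|b|\lesssim1$. By \eqref{Z} and Lemma \ref{constant}, we have $M_\theta(x)\sim M_\theta(x_b)$, and $M_{\theta'}(x)\sim M_{\theta'}(x_0)$ for every child $\theta'$ of $\theta$. So \eqref{sumgain} follows from
\begin{equation}\label{orth}
\int_V\psi(b)M_\theta(x_b)\,db\lesssim\Sigma:=\sum_{\theta'}M_{\theta'}(x_0),
\end{equation}
where $\psi\ge0$ is a suitable fixed bump function. If $V=\{0\}$, the integral means evaluation at $0$.

Expand the square defining $M_\theta$ over pairs of children $\theta',\theta''$. Each pair contributes $\int_Ve^{i\Phi(b)}a(b)\,db$, where
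\[
\Phi(b)=\phi^\la(x_b,\xi_{\theta'})-\phi^\la(x_b,\xi_{\theta''}).
\]
The amplitude $a$ is $\psi$ times the $\|\cdot\|_{(w)}$ inner product of
\[
\exp\big(i\phi^\la(x_b,\cdot)-i\phi^\la(x_b,\xi_{\theta'})\big)f_{\theta'}
\]
with its analogue for $\theta''$. Every $b$-derivative of this function equals $e^{i\phi^\la(x_0,\cdot)}f_{\theta'}$ times a multiplier satisfying (a) at level $w+1$. So (a) and (b) give
\[
|\partial^\beta a|\lesssim_\beta\big(M_{\theta'}(x_0)M_{\theta''}(x_0)\big)^{1/2}.
\]

Call $\theta'$ significant if $M_{\theta'}(x_0)\ge K^{-4n}\Sigma$. There are at most $K^{2n}$ pairs, so those with an insignificant member contribute $O(\Sigma)$.

Suppose both children are significant, and that $\ell=K^{w+1}|\xi_{\theta'}-\xi_{\theta''}|$ exceeds a large constant. Choose $\om\in\Omega$ within $\frac1{100}$ of the direction of $\xi_{\theta'}-\xi_{\theta''}$. The most likely children of $\theta'$ and $\theta''$ show that $\om$ is present at $w$. Hence $|\pi_V(\xi_{\theta'}-\xi_{\theta''})|\gtrsim|\xi_{\theta'}-\xi_{\theta''}|$. By \eqref{normal} we have $|\nabla\Phi|\sim\ell$, and the higher derivatives of $\Phi$ are $O(\ell)$. Integration by parts gains a factor $\ell^{-n-1}$. Schur's test now sums all significant pairs, and \eqref{orth} follows.

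If $V=\R^n$, the argument needs no information about present directions and works for every $w<J$. This gives the first assertion.
\end{proof}

\section{Appendix: Proof of the saturation lemma}

It remains to prove Lemma \ref{saturation}. In this section $o(1)$ denotes a quantity that tends to $0$ as $N\to\infty$ with $m,K$ fixed, uniformly in everything else.

By \eqref{split}, $\Delta_{j,\om}(w)\lessapprox1$ for each fixed $\cJ$. Since $J$ is chosen last, we may discard any set of pairs $(j,w)$ which depends only on $\cJ$ and has expected size $O_{m,K,N}(1)$. In particular we may assume $2N\le j\le J-N$. After one more such deletion we will prove, with $\cJ$ fixed, that
\begin{equation}\label{single}
\E\big[\Delta_{j,\om}(w)1_{\Xi_{j,w}}\big]\lesssim1/\log K+o(1).
\end{equation}
This implies the lemma when $N$ is large.

\medskip\noindent\emph{Step 1: coordinates.}
Let $t_*$ be the endpoint closest to $0$ of the interval of length $K^{\tau+1}$ specified by $[t]_{\tau+1}$. Let $(Y,t_*)$ be the point at time $t_*$ on the level curve of $Z_{\theta_J}$ through $x$. Note that $Y$ depends on $\tau$ but not on $j$. By \eqref{Z}, $|Y-y|\lesssim\delta|t-t_*|$. Put $\varrho=K^{\tau-j}=K^{w-k}$ and
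\[
\zeta=\frac{Z_{\theta_j}(x)}\varrho,\qquad\zeta'=\frac{Z_{\theta_j}(Y,t_*)}\varrho,\qquad u=\frac{t-t_*}{K^\tau},\qquad v=K^j(\xi_{\theta_J}-\xi_{\theta_j}).
\]
Then $|u|\le K$ and $|v|\lesssim1$. The vector $\varrho(\zeta-\zeta')$ is the increment of $Z_{\theta_j}-Z_{\theta_J}$ from $(Y,t_*)$ to $x$. So \eqref{normal} gives
\begin{equation}\label{transport}
\zeta=\zeta'+uv+O(\delta K).
\end{equation}
Let $\bar u=[t]_{\tau-N}$ and $\bar v=\theta_{j+N}$. We round $u$ and $v$ to functions of $\bar u$ and $\bar v$, which preserves \eqref{transport}.

\medskip\noindent\emph{Step 2: approximate independence.}
Enlarge the sample space by independent uniform shifts $U,U'\in[0,K^{2J+2N})^n$. Define the partitions
\begin{align*}
\cC_\ell&=\big(U,U',\theta_j,[t]_{\ell+1},[Z^j+U]_{\ell-j+N}\big),\\
\cD_i&=\big(U,U',\theta_i,[t]_{\tau+1},[Y+U']_{\tau-i}\big),
\end{align*}
and put $\cC=\cC_\tau$. For fixed $j$, $\cC_\ell$ becomes finer as $\ell$ decreases. For fixed $\tau$, $\cD_i$ becomes finer as $i$ increases. Let $\Lambda$ be the list of labels at $\cJ\cap[1,j]$. With $\mathsf H$ denoting Shannon entropy, set
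\begin{align*}
\e_1&=\mathsf H(\bar v,\Lambda|\cC_\tau)-\mathsf H(\bar v,\Lambda|\cC_{\tau-2N}),\\
\e_2&=\mathsf H(\bar u|\cD_{j-2N})-\mathsf H(\bar u|\cD_{j+N}).
\end{align*}
Both are nonnegative. For fixed $\cJ$ and $j$, the sum of $\e_1$ over $\tau$ telescopes and is $O_{m,K,N}(1)$. For fixed $\tau$, the same is true of the sum of $\e_2$ over all $j\in[2N,J-N]$. Moreover $\e_2$ does not depend on $\cJ$, and $\PP(j\in\cJ)\le m/J$. So after deleting an expected number $O_{m,K,N}(1)$ of pairs, we may assume $\e_1,\e_2\le K^{-N}$.

Fix $U$. On an atom of $\cC$, the vector $Y$ varies by $O(K^N\varrho)$, by \eqref{transport}. So the atom is split by $\cD_{j-2N}$ for a fraction $O(K^{-N})$ of the shifts $U'$. Now fix $U'$ instead. On an atom of $\cD_{j+N}$, the vector $\zeta$ varies by $O(K)$. So the atom is split by $\cC$ for a fraction $O(K^{1-N})$ of the shifts $U$. On each of these atoms $\bar u$ takes at most $K^{N+1}$ values. It follows that
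\[
\mathsf H(\bar u|\cC)\le\mathsf H(\bar u|\cD_{j-2N})+o(1),\qquad
\mathsf H(\bar u|\cC\vee\cD_{j+N})\ge\mathsf H(\bar u|\cD_{j+N})-o(1).
\]
In terms of conditional mutual information, we have shown that
\begin{equation}\label{mutual}
\mathsf I(\bar v,\Lambda\,;\,\cC_{\tau-2N}\,|\,\cC)=o(1),\qquad\mathsf I(\bar u\,;\,\cD_{j+N}\,|\,\cC)=o(1).
\end{equation}
Here $\cC_{\tau-2N}$ determines $\bar u$, and determines $\zeta$ up to $o(1)$. Likewise $\cD_{j+N}$ determines $\bar v$, and determines $\zeta'$ up to $o(1)$.

\medskip\noindent\emph{Step 3: approximate invariance.}
For probability measures on $\R^n$, let $\mathsf d(\nu,\nu')=\sup|\int F\,d(\nu-\nu')|$, the supremum being over $1$-Lipschitz $F$ with $0\le F\le1$. This metric is translation invariant and is dominated by the total variation distance. We write $\nu+b$ for the translate of $\nu$ by $b$.

Let $\cG=(\cC,\bar u,\Lambda)$. Let $\nu$ and $\nu_u$ be the laws of $\zeta$ given $\cG$ and given $(\cC,\bar u)$, respectively. Let $\nu'_v$ be the law of $\zeta'$ given $(\cC,\bar v)$. By \eqref{mutual}, the chain rule and Pinsker's inequality, the following hold with mean error $o(1)$:
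\begin{itemize}
\item both $\nu$ and the law of $\zeta$ given $(\cC,\bar u,\bar v)$ agree with $\nu_u$, in the metric $\mathsf d$;
\item the law of $\zeta'$ given $(\cC,\bar u,\bar v)$ agrees with $\nu'_v$, in the metric $\mathsf d$;
\item $\bar u$ and $\bar v$ are independent given $\cC$, in total variation.
\end{itemize}
By \eqref{transport}, we get $\E\,\mathsf d(\nu_u,\nu'_v+uv)=o(1)$ when $\bar u$ and $\bar v$ are sampled independently given $\cC$.

Given $\cC$, sample a copy $u_1$ of $u$ and copies $v_1,v_2$ of $v$, independently of each other and of the original sample point. For both $i=1$ and $i=2$, the measure $\nu_u$ is close in mean to $\nu_{u_1}+(u-u_1)v_i$. Hence, for some positive $\kappa=o(1)$,
\begin{equation}\label{invariance}
\E\,\mathsf d(\nu,\nu+b)\le\kappa^5,\qquad b=(u-u_1)(v_1-v_2).
\end{equation}

\medskip\noindent\emph{Step 4: a useful translation.}
Let $\Xi'$ be the event that $\om$ is present at $j$ and the following two conditions hold:
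\begin{itemize}
\item[(i)] each of the two caps selected for $(j,\om)$ has probability at least $\kappa$ given $\cC$;
\item[(ii)] a time $t'$ sampled given $\cC$ satisfies $|[t']_\tau-[t]_\tau|\ge2$ with probability at least $\kappa$.
\end{itemize}
This event is $\cG$-measurable. We claim that $\PP(\Xi_{j,w}\setminus\Xi')=o(1)$.

The partition $\cC$ is determined by $(x,\theta_j)$ and the shifts. So for a cap $\theta'$ of level $j+2$, the probability $\PP(\theta'|\cC)$ is the conditional mean of $\PP(\theta'|x,\theta_j)$. By Markov's inequality, summed over the at most $K^{2n}$ caps in $\theta_j$, condition (i) fails with probability at most $K^{7n}\kappa$.

On an atom of $\cR$, both $\theta_j$ and $[t]_{\tau+1}$ are constant. By \eqref{Z}, $Z^j$ varies there by $O(K^w+K^{\tau+1-j})=O(K^4\varrho)$. So $\cC$ splits the atom with probability $o(1)$, and we may assume that $\tau$ is active for $\cR\vee\cC$. By Markov's inequality, summed over the $K$ possible values of $[t]_\tau$, condition (ii) then fails with probability at most $2K\kappa$. This proves the claim.

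On $\Xi'$, with probability at least $\kappa^3$ given $\cG$, we have $|u-u_1|\ge\frac12$ while $v_1,v_2$ come from the two selected caps. In that case, with $e=e_{j,\om}$,
\begin{equation}\label{b}
K^{-1}\lesssim|b|\lesssim K,\qquad|\pi_{e^\perp}b|\lesssim|b|/K .
\end{equation}
By \eqref{invariance}, the conditional mean of $\mathsf d(\nu,\nu+b)$ given $\cG$ is at most $\kappa^4$ outside an event of probability $\kappa$. On each remaining atom of $\cG$ in $\Xi'$, there is therefore a vector $b$ satisfying \eqref{b} and $\mathsf d(\nu,\nu+b)\le\kappa$. Choose an integer multiple $b'$ of $b$ with $|b'|\sim K^k$. By the triangle inequality,
\begin{equation}\label{multiples}
\mathsf d(\nu,\nu+\ell b')=o(1)\qquad(1\le\ell\le K).
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Fix such an atom of $\cG$. In the space of $\zeta$, call the level sets of $[\varrho\zeta]_w$ cubes, and the level sets of $([\varrho\zeta]_{w+1},[\pi_{e^\perp}\varrho\zeta]_w)$ tubes. For $M\ge1$, let $E_M$ be the union of the sets $Q\cap T$, with $Q$ a cube and $T$ a tube, such that
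\[
\nu(Q\cap T)\ge MK^{-1}\nu(T)>0 .
\]
Each tube contains at most $K/M$ such sets. By \eqref{b}, for any $\zeta$ the unit balls around the points $\zeta+\ell b'$, $1\le\ell\le K$, together meet $O(1)$ tubes. Each cube meets $O(1)$ of these balls. So only $O(K/M)$ of the balls meet $E_M$. Testing \eqref{multiples} against $F=(1-\dist(\cdot,E_M))_+$ gives
\[
\nu(E_M)\le\frac1K\sum_{\ell=1}^K\int F(\zeta+\ell b')\,d\nu(\zeta)+o(1)\lesssim M^{-1}+o(1).
\]

Put $\Delta'=(1-I(\text{cube}\,|\,\text{tube}\vee\cG))_+$, so that $0\le\Delta'\le1$. If $M>1$ and $\Delta'\ge\log_KM$, then $\zeta\in E_M$. Integrating the last bound, we get $\E[\Delta'|\cG]\lesssim1/\log K+o(1)$ on the atoms under consideration. The rest of $\Xi_{j,w}$ has probability $o(1)$.

Finally, $\cG$ determines $\theta_j$, $\Lambda$ and $[t]_{w+j}$. So the conditioning in $\Delta'$ refines the conditioning in \eqref{split} for $(z-z_{\R e})(w,w+j,j)$, and $\Delta_{j,\om}(w)\lessapprox\Delta'$. This proves \eqref{single}, and with it Lemma \ref{saturation}. \qed

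\begin{thebibliography}{99}

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. 138 (2007).

\bibitem{CGLL} S. N. Chandler-Wilde, I. G. Graham, S. Langdon and M. Lindner, \emph{Condition number estimates for combined potential boundary integral operators in acoustic scattering}, J. Integral Equations Appl. 21 (2009).

\bibitem{CS} S. N. Chandler-Wilde and S. Sadeghi, \emph{Integral equation methods for scattering by general compact obstacles: wavenumber-explicit estimates}, arXiv:2601.19456.

\bibitem{DF} C. Demeter and Y. Fu, \emph{Decoupling for AD-regular sets on the parabola}, arXiv:2605.24109.

\bibitem{Du} X. Du, \emph{Upper bounds for Fourier decay rates of fractal measures}, J. Lond. Math. Soc. 102 (2020).

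\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. 186 (2017).

\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019).

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{Er} M. B. Erdo\u gan, \emph{A bilinear Fourier extension theorem and applications to the distance set problem}, Int. Math. Res. Not. (2005).

\bibitem{EP} S. Eswarathasan and M. Pramanik, \emph{Restriction of Laplace--Beltrami eigenfunctions to arbitrary sets on manifolds}, arXiv:1901.07018.

\bibitem{GS} J. Galkowski and H. F. Smith, \emph{Restriction bounds for the free resolvent and resonances in lossy scattering}, Int. Math. Res. Not. (2015).

\bibitem{Gr} B. Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. 15 (2005).

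\bibitem{HT} X. Han and M. Tacy, with an appendix by J. Galkowski, \emph{Sharp norm estimates of layer potentials and operators at high frequency}, arXiv:1403.6576.

\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$}, arXiv:1503.09043.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{LS} V. F. Lev and P. Y. Smeliansky, \emph{On addition of two distinct sets of integers}, Acta Arith. 70 (1995).

\bibitem{Ma} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets}, Mathematika 34 (1987).

\bibitem{Or} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, preprint (2024).

\bibitem{So} C. D. Sogge, \emph{Fourier integrals in classical analysis}, Cambridge University Press, 1993.

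\bibitem{Wo} T. Wolff, \emph{Decay of circular means of Fourier transforms of measures}, Int. Math. Res. Not. (1999).

\bibitem{P1} \emph{Sharp Fourier decay of fractal measures on the paraboloid in $\R^3$}, preprint, arXiv:2612.20943.

\bibitem{P2} \emph{Sharp $L^6$ Fourier estimates for Frostman measures on planar curves}, preprint, arXiv:2612.20912.

\end{thebibliography}

\end{document}
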